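\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\mC}{\mathbf{C}}
\newcommand{\mR}{\mathbf{R}}
\newcommand{\mW}{\mathbf{W}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Dmax}{\Delta_{\max}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\arsinh}{arsinh}

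\title{An $\ot(m)$ Algorithm for the\\ Generalized Minimum Cost Flow Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves the generalized minimum cost flow problem, with arbitrary gains and losses, to additive error $\eps$ in $\ot(m\log(U/\eps))$ arithmetic operations. Here the graph has $m$ edges and $n$ vertices and the data are bounded by $U$. Up to powers of $\log(U/\eps)$, Lee and Sidford obtained $\ot(m\sqrt n)$, and the best previous bound was $\ot(m+n^{3/2})$, due to Jiang, Kapralov, Li and Sidford. On sparse graphs, nearly linear time was known only when all gains equal one, by a very recent result of Wice. Our bound holds for every box constrained linear program in which each variable occurs in at most two equations. It also covers convex costs and concave gains that are described by self-concordant barriers.

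The algorithm has two parts. The first is a nearly linear time construction of sparse congestion approximators of polylogarithmic quality for graphs with gains. The second is a long step interior point method that uses such an approximator to return to the central path in nearly linear time, for any barrier on blocks of constant dimension.
\end{abstract}

\section{Introduction}

In a generalized flow network each edge $e$ has a gain $\gamma_e>0$, and a unit of flow that enters $e$ leaves it as $\gamma_e$ units. Gains model leakage, exchange rates and discounting. Ordinary flows are the case where all gains are one, and \emph{lossy} flows are the case where all gains are at most one. The generalized minimum cost flow problem asks for a cheapest flow that respects the capacities and meets given demands. It is the linear program
\begin{equation}\label{eq:lp}
\min\ c^Tx\quad\text{such that}\quad \mA^Tx=b,\quad l\le x\le u,
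\end{equation}
where row $e$ of $\mA\in\R^{m\times n}$ has $-1$ at the tail of $e$ and $\gamma_e$ at its head.

Lee and Sidford \cite{LS} solved both ordinary and lossy minimum cost flow in time $\ot(m\sqrt n\log^{O(1)}(U/\eps))$. The two problems have since moved apart. The ordinary problem can now be solved in nearly linear time \cite{Wice}. For sparse graphs with gains, the exponent $3/2$ of Daitch and Spielman \cite{DS} has not improved since 2008.

We close this gap. For every $\mA$ with at most two nonzero entries per row, we solve \eqref{eq:lp} to error $\eps$ in cost and in the equations using
\[
\ot(mL)\ \text{arithmetic operations},\qquad L=\log(mU/\eps),
\]
where $U$ bounds the data.\footnote{Throughout, $\ot(\cdot)$ hides powers of $\log(mL)$.} No interior point and no restriction on the gains is needed. The same bound holds for a convex generalization of \eqref{eq:lp} (Theorem~\ref{thm:main}). For lossy networks we return a flow that satisfies conservation exactly, in the sense of approximation used in \cite{DS,LS} (Theorem~\ref{thm:lossy}). For ordinary minimum cost flow we obtain an exact solution in $\ot(m\log U)$ operations (Theorem~\ref{thm:exact}).

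\subsection{Previous Work}

Daitch and Spielman \cite{DS} applied interior point methods to lossy flows. They showed that after a rescaling of the vertices the linear systems in these methods can be handled by Laplacian solvers. Lee and Sidford \cite{LS} reduced the number of iterations from about $\sqrt m$ to about $\sqrt n$. Jiang, Kapralov, Li and Sidford \cite{JKLS} made the iterations cheaper with data structures for lossy graphs, and reached nearly linear time when $m\ge n^{3/2}$. For convex generalized flows, a bound of $\ot(m+n\sqrt m)$ was given in \cite{TwoSparse}.

\begin{figure}[H]
\centering
\begin{tabular}{|c|l|c|}
\hline
Year & Authors & Running time\\
\hline\hline
2008 & Daitch and Spielman \cite{DS} & $\ot(m^{3/2}L^{O(1)})$\\ \hline
2013 & Lee and Sidford \cite{LS} & $\ot(m\sqrt n\,L^{O(1)})$\\ \hline
2025 & Jiang, Kapralov, Li and Sidford \cite{JKLS} & $\ot((m+n^{3/2})L^{O(1)})$\\ \hline
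2026 & This paper & $\ot(mL)$\\ \hline
\end{tabular}
\caption{High accuracy algorithms for minimum cost flow with losses or gains.}
\end{figure}

For ordinary flows, Chen et al.\ \cite{CKLPPS} gave an $m^{1+o(1)}$ time algorithm that also handles convex costs. As noted in \cite{JKLS}, no almost linear time reduction from generalized flow to that problem was known.

Two recent papers are the closest to ours in method. Jiang, Kyng and Z\"ocklein \cite{JKZ} solve dense linear programs in matrix multiplication time. They take long steps along the central path, use the fact that such a step is small in $\ell_1$, and recenter by applying coordinate mirror descent with importance sampling to a co-coercive fixed point equation. Wice \cite{Wice} solves ordinary minimum cost flow in time $\ot(m\log^{O(1)}U)$. He also takes long steps, and recenters in phases that each reduce a symmetric error by a constant factor. A phase writes the vertex potentials in terms of the cuts of a static congestion approximator \cite{Sherman,RST,Peng} and samples edges from these cuts. We use all of these ideas.

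\subsection{Our Approach}

As in \cite{Wice}, we need coordinates for the potentials $y$ in which $\norm{\mB y}_1$ is, up to logarithmic factors, an $\ell_1$ norm. Here $\mB$ is $\mA$ with its rows scaled at the current point. In an ordinary graph, $\norm{\mB y}_1$ is an integral of cut capacities over the level sets of $y$, so cuts give such coordinates. With gains this fails, because a constant potential has a cost on every edge whose gain is not one.

We therefore change variables to $y=\xi p$ for a positive vector $\xi$. Each row of $\mB$ then splits into an ordinary edge and an edge to a ground vertex. For a bad choice of $\xi$ these two terms cancel, and the ordinary graph overestimates $\norm{\mB y}_1$ by an unbounded factor. We show that the factor is $O(\log m)$ when $\xi$ nearly minimizes
\[
\sum_e h\big((\mB\xi)_e\big)-\sum_v\deg(v)\ln\xi_v,
\]
where $h$ is a smoothed absolute value. This is an $\ell_1$ counterpart of the rescaling in \cite{DS}.

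Finding $\xi$ is itself a generalized flow problem. However, a crude approximator is enough to solve it, and the quality of the resulting approximator does not depend on that of the crude one. So we can change $\mB$ by a factor of two at a time and restore the quality after each change. A similar continuation is used for $M$-matrices in \cite{AJSS}.

\subsection{Our Contributions}\label{sub:contrib}

Our main contribution is the congestion approximator for graphs with gains. Its cost per update does not depend on the range of the entries of $\mB$, which is why our running time is linear in $L$.

The second contribution is the centering procedure. The procedure of \cite{Wice} is built around the logarithmic barrier and uses linear coupling and stored tangents. That of \cite{JKZ} needs an explicit projection matrix. Ours is a single stochastic mirror descent on primal and dual variables together. It needs only a sparse approximator, and it applies to any self-concordant barrier on blocks of constant dimension.

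The result has limits. The algorithm is sequential, so it does not retain the $\ot(\sqrt n)$ depth of \cite{LS}. We count exact arithmetic operations and, unlike \cite{Wice}, do not analyze bit complexity. Our convex extension requires explicit barriers, and we do not claim that it contains all of \cite{TwoSparse}. Finally, we do not improve the bounds for general linear programs. Allowing three equations per variable would already capture all sparse linear programs, since a variable can be replaced by a chain of copies.

\subsection{Paper Organization}

Sections~\ref{sec:notation} and~\ref{sec:prelim} contain notation and the known results that we use. Section~\ref{sec:path} describes the path and the information that we maintain along it. Section~\ref{sec:progress} shows how to make progress given approximators, and Section~\ref{sec:gain} constructs them. Section~\ref{sec:algorithm} proves the main theorem and Section~\ref{sec:flow} applies it to flows. Two technical proofs are in the appendix.

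\section{Notation}\label{sec:notation}

\textbf{Vectors and matrices:} Matrices are in bold. Products, quotients and scalar functions of vectors are taken coordinatewise. The indicator vector of a set $S$ is $\one_S$. A matrix is \emph{two-sparse} if each row has at most two nonzero entries. It is a \emph{gain matrix} if each row has at most one positive and at most one negative entry.

\medskip\noindent
\textbf{Local norms:} For a barrier $\phi$ we write $\norm{h}_x=(h^T\nabla^2\phi(x)h)^{1/2}$, and $\norm{\cdot}_x^*$ for the dual norm.

\medskip\noindent
\textbf{Running time:} Time means the number of operations on real numbers. These are arithmetic, comparisons, square roots, $\exp$, $\ln$ and drawing a uniform random number. \emph{With high probability} means with probability at least $1-(mL)^{-c}$ for any constant $c$ fixed in advance. We assume $m\ge2$ and $\eps\in(0,1)$.

\section{Preliminaries}\label{sec:prelim}

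\subsection{The Problem}

We solve the convex program
\begin{equation}\label{eq:cp}
\OPT=\min\ c^Tx\quad\text{such that}\quad\mA^Tx=b,\quad x_i\in K_i\ \text{ for all }i\in[m].
\end{equation}
The vector $x$ consists of $m$ blocks $x_i$ of dimension at most $k$, where $k$ is a constant. Let $\mA_i$ be the rows of $\mA$ in block $i$. We assume that each $\mA_i$ has at most two nonzero columns, that each $K_i$ is compact and convex with nonempty interior, and that \eqref{eq:cp} is feasible. The number $U\ge2$ bounds the absolute values of the entries of $\mA$, $b$ and $c$, and the Euclidean norms of the points in each $K_i$. After discarding zero columns, $\mA$ has $n\le2m$ columns.

The case $k=1$ is \eqref{eq:lp} with a two-sparse matrix. With $k=3$, a block can hold the inflow, outflow and cost of an edge with a concave gain function and a convex cost.

\subsection{Block Barrier Functions}

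Each $K_i$ comes with a $\nu$-self-concordant barrier $\phi_i$, where $\nu\ge2$ is a constant. We can evaluate its gradient and Hessian in constant time, and we know a point $x_i^0$ with $\norm{\nabla\phi_i(x^0_i)}^*_{x_i^0}\le1/4$. For an interval $[l,u]$ we take $-\ln(x-l)-\ln(u-x)$ and the midpoint. We write $K=\prod_iK_i$ and $\phi(x)=\sum_i\phi_i(x_i)$. This is a barrier for $K$ with parameter $\nu m$. An \emph{interior point} is a point in the interior of $K$; it need not satisfy $\mA^Tx=b$.

\begin{lem}[{\cite[Theorems 4.1.5, 4.1.7, 4.2.4, 4.2.5]{Nesterov}}]\label{lem:sc}
Let $\phi$ be a $\nu$-self-concordant barrier for a compact convex set $K$ and let $x$ be an interior point. Then $\norm{\nabla\phi(x)}_x^*\le\sqrt\nu$, and:
\begin{enumerate}
\item If $\norm{x'-x}_x\le1$ then $x'\in K$.
\item For interior $x'$ we have $\ip{\nabla\phi(x')-\nabla\phi(x)}{x'-x}\ge u^2/(1+u)$, both for $u=\norm{x'-x}_x$ and for $u=\norm{\nabla\phi(x')-\nabla\phi(x)}^*_x$.
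\item For $x'\in K$ we have $\ip{\nabla\phi(x)}{x'-x}\le\nu$. If this inner product is nonnegative then $\norm{x'-x}_x\le\nu+2\sqrt\nu$.
\end{enumerate}
\end{lem}
The second case of (2) is the first case applied to the convex conjugate of $\phi$, which is self-concordant \cite[Section 2.4]{NN}.

\subsection{Congestion Approximators}

\begin{defn}
Let $\mB$ have $n$ columns and full column rank. A matrix $\mR\in\R^{n\times N}$ with nonzero columns $R_j$ is an \emph{$(\alpha,q)$-approximator} for $\mB$ if each row of $\mR$ has at most $q$ nonzero entries and every $y\in\R^n$ can be written as $y=\mR\pi$ with
\[
\sum_j|\pi_j|\,\norm{\mB R_j}_1\le\alpha\norm{\mB y}_1 .
\]
\end{defn}
Note that $N\le nq$. When we use an approximator we scale its columns so that the columns of $\mC=\mB\mR$ have $\ell_1$ norm one. Linear programming duality then gives the usual form of the definition:
\begin{equation}\label{eq:route}
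\text{for every $d\in\R^n$ there is $f$ with }\mB^Tf=d\text{ and }\norm{f}_\infty\le\alpha\norm{\mR^Td}_\infty .
\end{equation}

For an undirected capacitated graph, let $\capa(S)$ be the capacity of the edges that leave $S$.

\begin{thm}[\cite{RST,Peng}; see also \cite{LRW} and {\cite[Lemma 3.2]{Wice}}]\label{thm:rst}
Given a connected undirected graph with $m$ edges and integer capacities in $[1,W]$, one can compute in time $m\log^{O(1)}(mW)$ a family of vertex sets, with each vertex in $\log^{O(1)}(mW)$ of them, such that the following holds with probability at least $1/2$. Every demand $d$ that sums to zero and has $|d(S)|\le\capa(S)$ for all $S$ in the family can be routed with congestion $\log^{O(1)}(mW)$.
\end{thm}

We need a version for arbitrary capacities, which we derive in Appendix~\ref{app:scales}. For a graph on $\{0\}\cup[n]$ and $p\in\R^n$, put $p_0=0$ and let $\TV(p)$ be the sum over the edges $\{a,b\}$ of the capacity times $|p_a-p_b|$.

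\begin{lem}\label{lem:graph}
Given a connected graph on $\{0\}\cup[n]$ with $O(m)$ edges and positive real capacities, we can compute in time $\ot(m)$ a family of nonempty subsets of $[n]$, with each vertex in $\ot(1)$ of them, such that the following holds with high probability. Every $p\in\R^n$ is a combination $\sum_S\pi_S\one_S$ of these sets with $\sum_S|\pi_S|\capa(S)\le\ot(1)\cdot\TV(p)$.
\end{lem}

\section{Long Step Path Finding}\label{sec:path}

Until Section~\ref{sec:algorithm} we make two further assumptions, and we arrange both there. First, some interior point is feasible. Second, for each column $v$ of $\mA$ there is a one-dimensional block whose only nonzero entry is in column $v$.

\subsection{The Central Path}

For $t>0$ let $x(t)$ minimize $t\,c^Tx+\phi(x)$ subject to $\mA^Tx=b$, and define $y(t)$ by
\[
t\,c+\nabla\phi(x(t))=\mA y(t).
\]
For every feasible $x'$, Lemma~\ref{lem:sc}(3) gives
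\begin{equation}\label{eq:gap}
t\,c^T(x(t)-x')=\ip{\nabla\phi(x(t))}{x'-x(t)}\le\nu m .
\end{equation}

\subsection{Measuring Centrality}

We measure the distance between interior points by
\[
D(x,x')=\ip{\nabla\phi(x)-\nabla\phi(x')}{x-x'} .
\]
It is symmetric and is a sum of nonnegative terms $D_i$, one for each block. For the logarithmic barrier it is the error used in \cite{Wice}. Write $\rad(D)=D+\sqrt D$.

\begin{lem}\label{lem:D}
Let $x,x',x''$ be interior points, $D=D(x,x')$ and $D'=D(x',x'')$.
\begin{enumerate}
\item Both $\norm{x'-x}_x$ and $\norm{\nabla\phi(x')-\nabla\phi(x)}_x^*$ are at most $\rad(D)$. The same holds in each block with $D_i$ in place of $D$.
\item $D(x,x'')\le D+D'+2\rad(D)\rad(D')$.
\item In each block, the local norms at $x$ and $x'$ agree up to a factor $6\nu(1+D)$, and so do their duals.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows by solving the inequality in Lemma~\ref{lem:sc}(2) for $u$. For (2), expand $D(x,x'')$ around $x'$ and bound the two cross terms by (1), using the norms at $x'$.

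For (3), work in one block and let $u=1+2D\ge\rad(D)$. By (1) and Lemma~\ref{lem:sc}(1), the point $w=x'+(x'-x)/u$ lies in $K_i$, and $x'=(x+uw)/(1+u)$. If $\norm{h}_x\le1$ then $x\pm h\in K_i$, so $x'\pm h/(1+u)\in K_i$ by convexity. One of the two signs satisfies the condition in Lemma~\ref{lem:sc}(3). Hence $\norm{h}_{x'}\le(1+u)(\nu+2\sqrt\nu)\le6\nu(1+D)$. The other direction is symmetric.
\end{proof}

For an interior point $x$, choose a block diagonal matrix $\mW=\mW(x)$ with $\mW_i^T\mW_i=\nabla^2\phi_i(x_i)^{-1}$. By a QR factorization we can also ensure that at most one row of $\mW_i\mA_i$ has two nonzero entries. In each block, $\norm{\mW_ih}_2=\norm{h}^*_{x_i}$ and $\norm{\mW_i^Ta}_{x_i}=\norm{a}_2$. Define the scaled matrix and the dual residual
\[
\mB(x)=\mW(x)\mA,\qquad g_t(x,y)=\mW(x)\big(\mA y-t\,c-\nabla\phi(x)\big).
\]
Put $\Dmax=10\nu m$ and $\kappa=\sqrt k\,(1+\sqrt{10\nu})$.

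\begin{lem}\label{lem:l1}
If $D(x,x(t))\le\Delta\le\Dmax$, then $\mW^{-T}(x(t)-x)$ and $g_t(x,y(t))$ both have $\ell_1$ norm at most $\kappa\sqrt{m\Delta}$.
\end{lem}
\begin{proof}
We have $g_t(x,y(t))=\mW(\nabla\phi(x(t))-\nabla\phi(x))$. By Lemma~\ref{lem:D}(1), both norms are at most $\sqrt k\sum_i(D_i+\sqrt{D_i})\le\sqrt k(\Delta+\sqrt{m\Delta})\le\kappa\sqrt{m\Delta}$.
\end{proof}

\subsection{Frames and States}

Two entries of equal sign in a row are removed by a standard doubling of the columns \cite{Hochbaum}. For a two-sparse $\mB$, obtain $\mB^-$ by negating the second nonzero entry of each row that has two nonzero entries of equal sign. The \emph{cover} of $\mB$ is the matrix $\widehat\mB$ defined by
\begin{equation}\label{eq:cover}
\widehat\mB\,(w+y,\;w-y)=(\mB^-w+\mB y,\;\mB^-w-\mB y).
\end{equation}
In the variables $(y',y'')=(w+y,w-y)$, a row $Py_a+Qy_b$ with $PQ>0$ becomes the two rows $Py'_a-Qy''_b$ and $Py''_a-Qy'_b$. Every other row is copied once onto $y'$ and once onto $y''$. So $\widehat\mB$ is a gain matrix. The cover of $\mB(x)$ has full column rank, because each column contains the only nonzero entry of some row.

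A \emph{frame} for $x$ is a nonnegative $(\alpha_0,q_0)$-approximator for the cover of $\mB(x)$. The parameters $\alpha_0\ge6$ and $q_0\ge1$ are $\ot(1)$ and are fixed in Section~\ref{sec:gain}, where we prove the following.

\begin{thm}\label{thm:frame}
From a frame for $x$ we can compute in time $\ot(m)$:
\begin{enumerate}
\item an $(\alpha_0,2q_0)$-approximator for $\mB(x)$;
\item with high probability, a frame for any given interior point $x'$ with $D(x,x')\le m^{O(1)}$.
\end{enumerate}
\end{thm}

\begin{defn}
Let $e^{-O(L)}\le\Delta\le\Dmax$. A \emph{$\Delta$-state for $t$} consists of an interior point $x$, a vector $y$ and a frame for $x$, such that
\[
D(x,x(t))\le\Delta\qquad\text{and}\qquad\norm{g_t(x,y)}_1\le2\kappa\sqrt{m\Delta}.
\]
\end{defn}

\section{Progressing Along the Path}\label{sec:progress}

We show in turn how to double $t$, how to halve the error of $x$, and how to update $y$. We then combine the last two steps into a centering procedure.

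\subsection{Changing $t$}

\begin{lem}\label{lem:t}
Replacing $y$ by $2y$ turns a $1$-state for $t$ into a $\Dmax$-state for $2t$.
\end{lem}
\begin{proof}
The optimality conditions and \eqref{eq:gap} give $D(x(t),x(2t))=t\,c^T(x(t)-x(2t))\le\nu m$. By Lemma~\ref{lem:D}(2), $D(x,x(2t))\le1+\nu m+4\rad(\nu m)\le\Dmax$. The new residual is $2g_t(x,y)+\mW\nabla\phi(x)$. Its $\ell_1$ norm is at most $4\kappa\sqrt m+m\sqrt{k\nu}\le2\kappa\sqrt{m\Dmax}$.
\end{proof}

\subsection{Changing $x$}

\begin{thm}\label{thm:halve}
Given a $\Delta$-state for $t$ and $p\in(0,1/2)$ with $1/p=\ot(1)$, we can compute in time $\ot(m)$ an interior point $x'$ such that $D(x',x(t))\le\Delta/2$ with probability at least $1-p$.
\end{thm}

Let $\mR$ be the $(\alpha,q)$-approximator for $\mB=\mB(x)$ from Theorem~\ref{thm:frame}(1), and let $\mC=\mB\mR$. Let $C_{ij}$ be the part of column $j$ of $\mC$ in block $i$, and put $w_{ij}=\norm{C_{ij}}_1$. Then $\sum_iw_{ij}=1$ for each $j$, and for each $i$ at most $2q$ of the $w_{ij}$ are nonzero.

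We measure displacements in units of $\sigma=\sqrt{\Delta/m}$. Define
\[
x[a]=x+\sigma\mW^Ta,\qquad\psi(a)=\sigma^{-1}\mW\big(\nabla\phi(x[a])-\nabla\phi(x)\big),
\]
so that $\ip{a-a'}{\psi(a)-\psi(a')}=D(x[a],x[a'])/\sigma^2$. We know the vectors $g=g_t(x,y)/\sigma$ and $d=\mR^T(b-\mA^Tx)/\sigma$. Define $a^*$ by $x[a^*]=x(t)$. Then $\psi(a^*)=g+\mB(y(t)-y)/\sigma$. By Lemma~\ref{lem:l1}, $\norm{a^*}_1$ and $\norm{\psi(a^*)}_1$ are at most $\kappa m$, and $\norm g_1\le2\kappa m$. So there is $\pi^*$ with
\begin{equation}\label{eq:star}
\mC^Ta^*=d,\qquad\psi(a^*)=g+\mC\pi^*,\qquad\norm{a^*}_1+\norm{\pi^*}_1\le Z,\qquad\norm g_1\le Z,
\end{equation}
where $Z=4\alpha\kappa m$. We search for $z^*=(a^*,\pi^*)$.

Our iterate is $z=(a,\pi)=\sinh\theta$, which corresponds to the hyperbolic entropy of \cite{GHS}. The vector $a$ is unconstrained, and $x[a]$ may lie outside $K$. We obtain an interior point from $z$ through the following lemma, which is proved in Appendix~\ref{app:prox}.

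\begin{lem}\label{lem:prox}
Given a block $i$, a vector $w$ with $\norm w_2\le\ot(m)$ and a tolerance $\zeta$ with $1/\zeta=\ot(1)$, we can deterministically compute in time $\ot(1)$ a vector $\tilde a_i$ in the domain of $\psi_i$ with $\norm{\tilde a_i+\psi_i(\tilde a_i)-w}_2\le\zeta$.
\end{lem}

Let $\zeta=\sqrt{p/8}$ and $\beta=g+\mC\pi$. Let $\tilde a_i$ be the result of Lemma~\ref{lem:prox} for $w=a_i+\beta_i$. We define three residuals,
\[
r=a-\tilde a,\qquad s=\psi(\tilde a)-\beta,\qquad\rho=\mC^Ta-d,
\]
and note that $\norm{s_i-r_i}_2\le\zeta$ for all $i$. The search direction is
\[
G=(s+\mC\rho,\ \rho-\mC^Tr)=\sum_iG^{(i)} .
\]
Here $G^{(i)}$ equals $s_i+(\mC\rho)_i$ on block $i$ of $a$, equals $w_{ij}\rho_j-C_{ij}^Tr_i$ on coordinate $j$ of $\pi$, and is zero elsewhere. We sample block $i$ at the rate
\[
\lambda_i=\sum_{e\in\text{block }i}\big(\cosh\theta_e+|g_e|\big)+\sum_jw_{ij}\big(\cosh\theta_j+|\rho_j|\big),
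\]
where $e$ indexes coordinates of $a$ and $j$ indexes coordinates of $\pi$.

\begin{lem}\label{lem:direction}
Let $E=D(x[\tilde a],x(t))/\sigma^2$ and $S=\frac12\norm r_2^2+\frac12\norm s_2^2+\norm\rho_2^2$. Then
\begin{enumerate}
\item $\ip{G}{z-z^*}\ge E+S-m\zeta^2/2$;
\item $\norm{G^{(i)}}_\infty\le4\lambda_i$ for all $i$;
\item $\sum_i\lambda_i^{-1}\sum_\ell\cosh(\theta_\ell)\,(G^{(i)}_\ell)^2\le8qS$, where $\ell$ ranges over all coordinates of $z$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:star}, $\rho=\mC^T(a-a^*)$ and $\psi(\tilde a)-\psi(a^*)=\mC(\pi-\pi^*)+s$. Therefore
\[
E=\ip{a-a^*-r}{\mC(\pi-\pi^*)+s}=\ip{s}{a-a^*}+\ip{\rho-\mC^Tr}{\pi-\pi^*}-\ip rs .
\]
Also $\ip{\mC\rho}{a-a^*}=\norm\rho_2^2$. Hence $\ip G{z-z^*}=E+\ip rs+\norm\rho_2^2$. Part (1) follows from $2\ip rs=\norm r_2^2+\norm s_2^2-\norm{r-s}_2^2$.

For (2), note that $\norm{a_i}_1+\norm{\beta_i}_1\le\lambda_i$ and $\zeta\le1\le\lambda_i$. Since $\ip{\tilde a_i}{\psi_i(\tilde a_i)}\ge0$, both $\tilde a_i$ and $\psi_i(\tilde a_i)$ have Euclidean norm at most $\norm{\tilde a_i+\psi_i(\tilde a_i)}_2\le2\lambda_i$. So $\norm{r_i}_2,\norm{s_i}_2\le3\lambda_i$. Now use $\sum_jw_{ij}|\rho_j|\le\lambda_i$ and $w_{ij}\le1$.

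For (3), fix $i$. Since $\cosh\theta_e\le\lambda_i$ and $\sum_jw_{ij}\le2q$, the coordinates of $a$ contribute at most
\[
2\norm{s_i}_2^2+2\Big(\sum_jw_{ij}|\rho_j|\Big)^2\le2\norm{s_i}_2^2+4q\sum_jw_{ij}\rho_j^2 .
\]
Since $\sum_jw_{ij}\cosh\theta_j\le\lambda_i$, the coordinates of $\pi$ contribute at most
\[
\sum_j\frac{w_{ij}\cosh\theta_j}{\lambda_i}\cdot2w_{ij}\big(\rho_j^2+\norm{r_i}_2^2\big)\le2\sum_jw_{ij}\rho_j^2+2\norm{r_i}_2^2 .
\]
Summing over $i$ gives $2\norm r_2^2+2\norm s_2^2+(4q+2)\norm\rho_2^2\le8qS$.
\end{proof}

Let $\Phi_0$ be the dimension of $z$ plus $Z\arsinh(2Z)$. Note that $Z\le\Phi_0=\ot(m)$.

\begin{center}
\begin{tabular}{|l|}
\hline
$x'=\texttt{halveError}(\text{state},p)$\\
\hline\hline
1. $\eta=1/(8q)$, \ $\Lambda=36q\Phi_0/p$, \ $T=\lceil8\Phi_0\Lambda/(\eta mp)\rceil$, \ $\theta=0$.\\ \hline
2. Draw $\tau$ uniformly from $\{0,\dots,T-1\}$. Abort if $\sum_i\lambda_i$ ever exceeds $\Lambda$.\\ \hline
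3. Repeat $\tau$ times: draw block $i$ with probability $\lambda_i/\Lambda$ and set $\theta\leftarrow\theta-\eta G^{(i)}/\lambda_i$.\\
\quad\ With the remaining probability, leave $\theta$ unchanged.\\ \hline
4. Output $x[\tilde a]$.\\ \hline
\end{tabular}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:halve}]
Consider the potential
\[
\Phi(\theta)=\sum_\ell\big(\cosh\theta_\ell-z_\ell^*\theta_\ell\big)+Z\arsinh(2Z).
\]
It has $\Phi(0)=\Phi_0$ and $\nabla\Phi=z-z^*$. Since $\frac12\cosh\theta_\ell-z^*_\ell\theta_\ell\ge-|z^*_\ell|\arsinh(2|z^*_\ell|)$, we have $\sum_\ell\cosh\theta_\ell\le2\Phi$. Each row of $\mC$ has $\ell_1$ norm at most $2q$, so $\norm\rho_1\le2q(2\Phi+Z)$. Therefore
\begin{equation}\label{eq:rate}
\sum_i\lambda_i=\sum_\ell\cosh\theta_\ell+\norm g_1+\norm\rho_1\le4q(2\Phi+Z).
\end{equation}
In particular we do not abort while $\Phi\le4\Phi_0/p$.

By Lemma~\ref{lem:direction}(2), a step changes each coordinate of $\theta$ by at most one. For $|h|\le1$ we have $\cosh(u+h)\le\cosh u+h\sinh u+h^2\cosh u$. By parts (1) and (3) of the lemma, the expected change of $\Phi$ in one step is at most
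\begin{equation}\label{eq:drift}
-\frac\eta\Lambda\ip G{z-z^*}+\frac{\eta^2}\Lambda\cdot8qS\le-\frac\eta\Lambda\Big(E-\frac{m\zeta^2}2\Big).
\end{equation}

For the analysis, let the loop run for $T$ steps, stopping only if it aborts. Let $X_h$ be the potential after $h$ steps plus $(T-h)\eta m\zeta^2/(2\Lambda)$, frozen at an abort. By \eqref{eq:drift}, $X_h$ is a nonnegative supermartingale, and our choice of $T$ and $\zeta$ gives $X_0\le2\Phi_0$. By the maximal inequality and \eqref{eq:rate}, we abort with probability at most $p/2$. Again by \eqref{eq:drift}, the sum of $E$ over the steps before an abort has expectation at most $2\Phi_0\Lambda/\eta$. So the probability that we output a point with $E>m/2$ is at most $4\Phi_0\Lambda/(\eta mT)\le p/2$. Finally, $E\le m/2$ means that $D(x[\tilde a],x(t))\le\Delta/2$.

It remains to implement a step in time $\ot(1)$, since $T=\ot(m)$. We store $\theta$ and $\rho$. A binary tree of partial sums holds the weight $\sum_{e\in\text{block }i}(\cosh\theta_e+|g_e|)$ of each block and the weight $\cosh\theta_j+|\rho_j|$ of each column. We draw a leaf with probability equal to its weight divided by $\Lambda$. If it is a column $j$, we then draw a block $i$ with probability $w_{ij}$. This selects $i$ with probability $\lambda_i/\Lambda$. Computing $\lambda_i$ and $G^{(i)}$ reads $O(q)$ stored numbers and calls Lemma~\ref{lem:prox} once, with $\norm w_2\le\lambda_i\le\Lambda$. The step changes $O(q)$ entries of $\theta$ and $\rho$. The whole of $\tilde a$ is computed only in line 4.
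\end{proof}

\subsection{Changing $y$}

\begin{lem}\label{lem:move}
Suppose we have a $\Delta$-state for $t$ and an interior point $x'$ with $D(x',x(t))\le\Delta'$, where $\Delta/m^{O(1)}\le\Delta'\le\Delta$. With high probability we can complete $x'$ to a $\Delta'$-state in time $\ot(m)$.
\end{lem}
\begin{proof}
As $\Delta=O(m)$, Lemma~\ref{lem:D}(2) gives $D(x,x')=O(m\Delta)=O(m^2)$. Theorem~\ref{thm:frame} gives a frame for $x'$ and an $(\alpha,q)$-approximator $\mR$ for $\mB=\mB(x')$. By Lemma~\ref{lem:D}(1) and (3), the residual $g=g_t(x',y)$ has $\norm g_1\le m^{O(1)}\sqrt{\Delta'}$. By Lemma~\ref{lem:l1}, the minimum $\mu$ of $\norm{g+\mB w}_1$ over $w$ is at most $\kappa\sqrt{m\Delta'}$.

A minimizer has $\norm{\mB w}_1\le2\norm g_1$, so it equals $\mR\pi$ with $\norm\pi_1\le2\alpha\norm g_1$. The function $\pi\mapsto\norm{g+\mC\pi}_1$ is $1$-Lipschitz in the $\ell_1$ norm. With $T$ subgradients, entropic mirror descent minimizes such a function over an $\ell_1$ ball of radius $\varrho$ in $\R^N$ to error $O(\varrho\sqrt{\log(2N)/T})$ \cite{NY,BT}. So in time $\ot(m)$ we can update $y$ to a vector whose residual has norm at most $\mu+\norm g_1/4$. After $O(\log m)$ such updates the norm is at most $2\kappa\sqrt{m\Delta'}$.
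\end{proof}

\subsection{Centering}

We cannot evaluate $D(x,x(t))$, so we amplify the success probability by comparing independent trials, as in \cite{NY}.

\begin{thm}\label{thm:center}
Given a $\Delta$-state for $t$ and $\Delta'$ with $\Delta/m^{O(1)}\le\Delta'\le\min\{1,\Delta\}$, we can compute a $\Delta'$-state for $t$ with high probability in time $\ot(m)$.
\end{thm}
\begin{proof}
Let $\delta=\Delta'/100$. A \emph{trial} alternates Theorem~\ref{thm:halve} and Lemma~\ref{lem:move} for $h=O(\log m)$ rounds with $p=1/(10h)$, until the error bound is at most $\delta$. It succeeds with probability at least $3/4$. We discard a trial that aborts, meets an undefined operation or exceeds its time bound. Run $O(\log(mL))$ independent trials from the given state. With high probability more than half of them succeed.

By Lemma~\ref{lem:D}(2), two points within $\delta'\le1$ of a third are within $10\delta'$ of each other. So successful outputs are pairwise within $10\delta$. Choose an output $x'$ that is within $10\delta$ of the outputs of more than half of the trials. One of these trials is successful, so $D(x',x(t))\le100\delta=\Delta'$. Apply Lemma~\ref{lem:move} to the given state and $x'$.
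\end{proof}

\section{Congestion Approximators for Gain Matrices}\label{sec:gain}

We now prove Theorem~\ref{thm:frame}. The main step improves a crude approximator to one of fixed quality.

\begin{thm}\label{thm:boost}
There are $\alpha_0,q_0=\ot(1)$ with the following property. Let $\mB$ be a gain matrix with $O(m)$ rows and full column rank. Given a nonnegative $(\alpha,q)$-approximator for $\mB$, with high probability we can compute a nonnegative $(\alpha_0,q_0)$-approximator for $\mB$ in time $\ot(m(\alpha q)^{O(1)})$.
\end{thm}

In the next two subsections $\mB$ is such a matrix. We discard its zero rows and let $m$ bound the number of rows. Let $\mu_v\ge1$ be the number of nonzero entries in column $v$, so that $\sum_v\mu_v\le2m$.

\subsection{Balanced Scalings}

\begin{defn}
A vector $\xi\in\R^n_{>0}$ is \emph{balanced} if there is $f$ with
\[
\norm f_\infty\le2,\qquad\mB^Tf=\mu/\xi,\qquad f_e\sign(\mB\xi)_e\ge\tfrac12\ \text{ whenever }|(\mB\xi)_e|\ge1 .
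\]
\end{defn}

Fix $\xi>0$ and write $y=\xi p$. After negating some rows, and the matching entries of $f$, each row has the form
\begin{equation}\label{eq:split}
(\mB y)_e=P_ep_a-Q_ep_b=Q_e(p_a-p_b)+\ell_ep_a,\qquad Q_e\ge0,\quad\ell_e=P_e-Q_e=(\mB\xi)_e\ge0 .
\end{equation}
Here $a=a(e)$ and $b=b(e)$, and $Q_e=0$ if the row has one nonzero entry. Let $G_\xi$ be the graph on $\{0\}\cup[n]$ that has, for each row, an edge $\{a,b\}$ of capacity $Q_e$ and an edge $\{a,0\}$ of capacity $\ell_e$. Edges of capacity zero are omitted.

\begin{lem}\label{lem:hardy}
If $\xi$ is balanced, then for all $y=\xi p$ the variation of $p$ in $G_\xi$ satisfies
\[
\norm{\mB y}_1\le\TV(p)\le O(\log m)\norm{\mB y}_1 .
\]
\end{lem}
\begin{proof}
By \eqref{eq:split}, $\norm{\mB y}_1\le\TV(p)\le\norm{\mB y}_1+2\sum_e\ell_e|p_{a(e)}|$. It suffices to bound the last sum. Replacing $p$ by $|p|$ leaves this sum unchanged and does not increase $\norm{\mB y}_1$, since $P_e,Q_e\ge0$. So assume that $p\ge0$ and $\norm{\mB y}_1\le1$. Then
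\begin{equation}\label{eq:mass}
\sum_v\mu_vp_v=f^T\mB y\le2 .
\end{equation}
Call row $e$ \emph{heavy} if $\ell_e\ge1$ and \emph{light} otherwise. By \eqref{eq:mass}, $p\le2$, and the light rows contribute at most $2$ to the sum.

For $\tau>0$ let $H(\tau)$ be the sum of $\ell_e$ over the heavy rows with $p_{a(e)}\ge\tau$. We test $f$ against the truncation $w=\mB(\xi\min(p,\tau))$. By \eqref{eq:mass}, $f^Tw=\sum_v\mu_v\min(p_v,\tau)\le2$. We bound each term $f_ew_e$ from below.
\begin{itemize}
\item If $e$ is heavy and $p_a\ge\tau$, then $w_e\ge\ell_e\tau$ and $f_e\ge1/2$. So $f_ew_e\ge\ell_e\tau/2$.
\item If $e$ is heavy and $p_a<\tau$, then $w_e\ge(\mB y)_e$ and $0<f_e\le2$. So $f_ew_e\ge-2|(\mB y)_e|$.
\item If $e$ is light, then $|w_e|\le Q_e|p_a-p_b|+\ell_ep_a\le|(\mB y)_e|+2\ell_ep_a$. So $f_ew_e\ge-2|(\mB y)_e|-4\ell_ep_a$.
\end{itemize}
Summing gives $\tau H(\tau)/2\le2+2+8$, that is, $H(\tau)\le24/\tau$.

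We also have $\sum_ef_e\ell_e=\sum_v\mu_v\le2m$, and the light rows contribute at least $-2m$ to this sum. Hence $H(\tau)\le8m$ for all $\tau$. Therefore
\[
\sum_{e\text{ heavy}}\ell_ep_{a(e)}=\int_0^2H(\tau)\,d\tau\le8+24\ln(2m).\qedhere
\]
\end{proof}

\subsection{Computing a Balanced Scaling}

We use coordinate descent along the columns of the given approximator. The updates are lazy and are charged to $\ell_1$ movement, as in \cite{CKLPPS}.

\begin{lem}\label{lem:balance}
Given a nonnegative $(\alpha,q)$-approximator $\mR$ for $\mB$, we can deterministically compute a balanced vector in time $\ot(m(\alpha q)^{O(1)})$.
\end{lem}
\begin{proof}
Let $h(u)=u^2/2$ for $|u|\le1$ and $h(u)=|u|-1/2$ otherwise. Define
\[
\Psi(\xi)=\sum_eh\big((\mB\xi)_e\big)-\sum_v\mu_v\ln\xi_v .
\]
Its derivative along $R_j$ is
\[
\partial_j=\sum_e\mC_{ej}h'\big((\mB\xi)_e\big)-\vartheta_j,\qquad\text{where }\ \vartheta_j=\sum_v\mu_v\mR_{vj}/\xi_v\ge0 .
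\]
The first sum is at most one in absolute value. Suppose that $|\partial_j|\le1/(2\alpha)$ for all $j$. By \eqref{eq:route} there is $f'$ with $\norm{f'}_\infty\le1/2$ and $\mB^Tf'=\mu/\xi-\mB^Th'(\mB\xi)$. Then $f=h'(\mB\xi)+f'$ shows that $\xi$ is balanced. So it suffices to make all derivatives this small.

\emph{Starting point.} We start at $\xi^0=\sum_jR_j$, which has $\norm{\mB\xi^0}_1\le N\le mq$. Since $\mR\ge0$, every $y$ satisfies $|y|\le\alpha\norm{\mB y}_1\xi^0$ coordinatewise. In particular $\xi^0>0$. Moreover, any $\xi>0$ with $\norm{\mB\xi}_1=u$ satisfies
\[
\Psi(\xi)-\Psi(\xi^0)\ge u-m/2-mq-2m\ln(1+\alpha u)\ge-mq-O(m\log(\alpha m)).
\]

\emph{Steps.} Let $\delta=1/(12\alpha)$. We keep estimates $\tilde u_e$ of $(\mB\xi)_e$ and $\tilde\xi_v$ of $\xi_v$ with
\begin{equation}\label{eq:lazy}
|\tilde u_e-(\mB\xi)_e|\le\delta/8,\qquad|\tilde\xi_v-\xi_v|\le\delta\tilde\xi_v/8 .
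\end{equation}
Let $\tilde\partial_j$ and $\tilde\vartheta_j$ be computed from these estimates. Then $|\tilde\vartheta_j-\vartheta_j|\le\delta\tilde\vartheta_j/4$ and $|\tilde\partial_j-\partial_j|\le\delta(1+\tilde\vartheta_j)/4$. While some $j$ has $|\tilde\partial_j|\ge\delta(1+\tilde\vartheta_j)$, we set
\[
\xi\leftarrow\xi-s\sign(\tilde\partial_j)R_j,\qquad s=\frac{\delta}{8(1+\tilde\vartheta_j)} .
\]
Each $\xi_v$ changes by a relative amount of at most $s\vartheta_j\le\delta/4$. We use $h''\le1$, $\mu_v\ge1$, and $-\ln(1+u)\le-u+u^2$ for $|u|\le1/2$. The change in $\Psi$ is at most
\[
-s|\partial_j|+s^2\big(\tfrac12+\vartheta_j^2\big)\le-\tfrac34s\delta(1+\tilde\vartheta_j)+4s^2(1+\tilde\vartheta_j)^2=-\delta^2/32 .
\]
So there are $O(\alpha^2m(q+\log(\alpha m)))$ steps. At the end, $\tilde\vartheta_j-1\le|\tilde\partial_j|<\delta(1+\tilde\vartheta_j)$ for every $j$. This gives $\tilde\vartheta_j\le2$ and $|\partial_j|\le15\delta/4\le1/(2\alpha)$, as required.

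\emph{Implementation.} We store $\xi$ as $\mR\pi$, so one entry of $\xi$ or $\mB\xi$ can be computed in time $O(q)$. We also store the total distance that each $\pi_j$ has traveled. Let $M_j$ denote the distance it has traveled since the estimate in question was last recomputed. We recompute $\tilde u_e$ as soon as some $j$ has $|\mC_{ej}|M_j>\delta/(16q)$. We recompute $\tilde\xi_v$ as soon as some $j$ has $\mR_{vj}M_j/\tilde\xi_v>\delta/(8q)$. Rows of $\mC$ and $\mR$ have at most $2q$ and $q$ nonzero entries, so this maintains \eqref{eq:lazy}.

A heap for each $j$ holds these deadlines. A recomputation changes $O(q)$ deadlines and $O(q)$ of the values $\tilde\partial_j,\tilde\vartheta_j$, and we update the list of eligible $j$ at the same time. One step adds a total of
\[
s\Big(\sum_e|\mC_{ej}|+\sum_v\mR_{vj}/\tilde\xi_v\Big)\le s(1+\tilde\vartheta_j)=\delta/8
\]
to the monitored quantities. Each recomputation resets one that exceeds $\delta/(16q)$. So there are at most $2q$ recomputations per step on average.
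\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
Compute a balanced $\xi$ by Lemma~\ref{lem:balance}. The graph $G_\xi$ is connected, because $\TV(p)\ge\norm{\mB(\xi p)}_1>0$ for $p\ne0$. Apply Lemma~\ref{lem:graph} to it and output the columns $\xi\one_S$. They are nonnegative, and each coordinate is nonzero in $\ot(1)$ of them. For $y=\xi p$, the decomposition of $p$ gives $y=\sum_S\pi_S\,\xi\one_S$. By both inequalities of Lemma~\ref{lem:hardy},
\[
\sum_S|\pi_S|\,\norm{\mB(\xi\one_S)}_1\le\sum_S|\pi_S|\capa(S)\le\ot(1)\cdot\TV(p)\le\ot(1)\cdot\norm{\mB y}_1 .
\]
None of these bounds depends on $\alpha$ or $q$.
\end{proof}

\subsection{Maintaining the Frame}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Let $\mB=\mB(x)$. By \eqref{eq:cover},
\begin{equation}\label{eq:covernorm}
\norm{\widehat\mB(w+y,w-y)}_1=2\sum_e\max\big\{|(\mB^-w)_e|,\,|(\mB y)_e|\big\}.
\end{equation}
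For (1), replace each column $(R_j',R_j'')$ of the frame by $(R_j'-R_j'')/2$, and drop zero columns. By \eqref{eq:covernorm}, the norm of the new column under $\mB$ is at most half the norm of the old one under $\widehat\mB$. Also $\norm{\widehat\mB(y,-y)}_1=2\norm{\mB y}_1$. So a decomposition of $(y,-y)$ in the frame gives the required decomposition of $y$.

For (2), let $\mB'=\mB(x')$. By Lemma~\ref{lem:D}(3), $\norm{\mB_iy}_2$ and $\norm{\mB'_iy}_2$ agree up to a factor $m^{O(1)}$ for every block $i$ and every $y$. The same holds for $\mB^-$ and $\mB'^-$. To see this, let $\mA_i$ be supported on columns $a$ and $b$, and let $\bar w$ be $w$ with $w_b$ negated. At most one row of $\mB_i$ has two nonzero entries. Hence $\norm{\mB_i^-w}_2$ is the minimum of $\norm{\mB_iw}_2$ and $\norm{\mB_i\bar w}_2$ if $w_aw_b\ge0$, and their maximum otherwise. The same formula holds for $\mB'$. By \eqref{eq:covernorm}, the norms $\norm{\widehat\mB\,\cdot\,}_1$ and $\norm{\widehat{\mB'}\,\cdot\,}_1$ therefore agree up to a known factor $F=m^{O(1)}$.

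For $s=0,\dots,\lceil2\log_2F\rceil$ let $\mB^{(s)}$ be the gain matrix obtained by stacking $2^{-s}F\,\widehat\mB$ on $\widehat{\mB'}$. Consider the sequence $F\widehat\mB,\mB^{(0)},\mB^{(1)},\dots,\widehat{\mB'}$. For two consecutive matrices, one of the two norms lies between the other and twice the other. So an $(\alpha_0,q_0)$-approximator for one is a $(2\alpha_0,q_0)$-approximator for the next, and Theorem~\ref{thm:boost} restores the quality to $\alpha_0$. This takes $O(\log m)$ calls in total.
\end{proof}

\section{The Algorithm}\label{sec:algorithm}

We now drop the extra assumptions of Section~\ref{sec:path} and prove our main theorem.

\begin{thm}\label{thm:main}
Given a feasible instance of \eqref{eq:cp} with barriers as in Section~\ref{sec:prelim}, the algorithm $\texttt{solve}$ runs in time $\ot(m\log(mU/\eps))$. With high probability it outputs $x\in K$ with
\[
c^Tx\le\OPT+\eps\qquad\text{and}\qquad\norm{\mA^Tx-b}_1\le\eps .
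\]
In particular this holds for \eqref{eq:lp} whenever $\mA$ is two-sparse.
\end{thm}

Let $V=kmU^2$, which bounds $|c^Tx|$ on $K$. Put $Y=100V$ and $M=4(2V+1)/\eps$. For each $v\in[n]$ we add two variables $z_v^+,z_v^-\in[0,Y]$ of cost $M$, and we replace the equations by $\mA^Tx+z^+-z^-=b$. We mark objects of this extended problem with a bar. It has $\bar m\le5m$ blocks, and its optimum is at most $\OPT$. The point $\bar x^0$ given by $x^0$ and $z^\pm=Y/2\pm(b-\mA^Tx^0)/2$ is feasible and interior, because $\norm{b-\mA^Tx^0}_\infty\le2V$. So the extended problem satisfies both assumptions of Section~\ref{sec:path}.

\begin{center}
\begin{tabular}{|l|}
\hline
$x=\texttt{solve}(\eps)$\\
\hline\hline
1. Set $t=1/(4kMY)$. Form the state with point $\bar x^0$, $y=0$ and frame $\mI$.\\ \hline
2. Compute a $1$-state for $t$ by Theorem~\ref{thm:center}.\\ \hline
3. If $t<4\nu\bar m/\eps$, double $t$ and $y$ and go to line 2.\\ \hline
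4. Halve the error bound by Theorem~\ref{thm:center} until it is at most $(\eps/8V)^2$.\\ \hline
5. Output the original blocks of the current point.\\ \hline
\end{tabular}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first check that line 1 gives a $\Dmax$-state. By Lemma~\ref{lem:sc}(1), $\norm{\mW_i}_2\le U$ for the original blocks and $\norm{\mW_i}_2\le Y$ for the new ones. In every block, $\nabla\bar\phi(\bar x^0)$ and $t\bar c$ each have dual local norm at most $1/4$. So the residual has $\ell_1$ norm at most $\sqrt k\,\bar m/2$. Since $\bar x^0$ is feasible, Lemma~\ref{lem:D}(1) shows that $D=D(\bar x^0,\bar x(t))$ satisfies
\[
D=\ip{\nabla\bar\phi(\bar x^0)+t\bar c}{\bar x^0-\bar x(t)}\le\tfrac12\sum_i\rad(D_i)\le\tfrac12\big(D+\sqrt{\bar mD}\big).
\]
Hence $D\le\bar m$.

In the cover of the scaled matrix, each column meets two rows of new variables. These rows have a single entry, of absolute value between $Y/4$ and $Y$. The other entries of the column have absolute sum at most $V$. So each column has $\ell_1$ norm at most $3Y$, while the image of any vector $w$ has $\ell_1$ norm at least $Y\norm w_1/2$. Thus $\mI$ is a $(6,1)$-approximator, and hence a frame.

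By Lemma~\ref{lem:t}, we have a $\Dmax$-state each time we reach line 2. There are $O(L)$ calls to Theorem~\ref{thm:center} in total. They take time $\ot(mL)$, and with high probability all of them succeed.

For the final $t$, \eqref{eq:gap} gives $\bar c^T\bar x(t)\le\OPT+\eps/4$. The new variables of $\bar x(t)$ therefore sum to at most $(2V+1)/M=\eps/4$. So the original blocks of $\bar x(t)$ have cost at most $\OPT+\eps/4$ and violate the equations by at most $\eps/4$ in $\ell_1$. By Lemma~\ref{lem:D}(1), each block of the output is within Euclidean distance $2U\cdot\eps/(8V)$ of the corresponding block of $\bar x(t)$. This changes the cost and the violation by at most $\eps/2$ each.
\end{proof}

\section{Generalized Minimum Cost Flow}\label{sec:flow}

Theorem~\ref{thm:main} applies directly to generalized maximum flow and generalized minimum cost flow, with any gains bounded by $U$. It satisfies the capacities exactly and the demands up to $\eps$. We now give two settings in which the output can be made exactly feasible. Both roundings adapt those of Daitch and Spielman \cite{DS}.

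Consider first a lossy network with a source $s$ and a sink $t$. The gains lie in $(0,1]$, the capacities are integers in $[1,U]$ and the costs are integers in $[0,U]$. A flow must satisfy conservation at all vertices other than $s$ and $t$, and its value is the net inflow at $t$. Let $F$ be the maximum value and let $Q$ be the minimum cost of a flow of value $F$.

\begin{thm}\label{thm:lossy}
With high probability, we can compute a flow of value at least $F-\eps$ and cost at most $Q$ in time $\ot(m\log(mU/\eps))$.
\end{thm}
\begin{proof}
By flow decomposition, a flow in a lossy network dominates a sum of flows along $s$-$t$ paths that has at least the same value. So we may delete the edges that enter $s$ or leave $t$.

We first find, for a given $\zeta\in(0,1)$, a flow of value at least $F-\zeta$ and cost at most $Q+\zeta$. Let $M=2mU^2/\zeta$, and let $\delta<\theta<1$ be small parameters. Use Dijkstra's algorithm to compute trees of maximum gain paths from $s$ and to $t$. Delete each vertex $v$ for which the best gain from $s$ to $v$ times the best gain from $v$ to $t$ is less than $\theta$. The tree paths of the remaining vertices survive. Dropping the destroyed paths of an optimal flow loses at most $\theta mU$ in value and does not raise its cost.

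Apply Theorem~\ref{thm:main} with error $\delta$ to minimize the cost minus $M$ times the value. Multiply the result by $1-\delta/\theta$. Supply every deficit from $s$ along the first tree, and send every excess to $t$ along the second. This takes linear time and adds at most $\delta/\theta$ to each edge, so we obtain an exact flow $f$. Its objective is at most
\[
Q-MF+M\theta mU+\delta+(\delta/\theta)(mU^2+MmU).
\]
For $\theta$ and $\delta$ that are suitable powers of $\zeta/(2mU)$, this is at most $Q-MF+\zeta$. The value of $f$ is at most $F$, so its cost is at most $Q+\zeta$. Its cost is nonnegative, so its value is at least $F-(Q+\zeta)/M\ge F-\zeta$.

Now take $\eta=\eps/(2mU)$ and $\zeta=\eta\eps/4$. If $f$ has cost at least $\eps/4$, then $(1-\eta)f$ has cost at most $Q$ and value at least $F-\eps$. Otherwise the edges of positive cost carry less than $\eps/4$ in total. The edges of cost zero then support a flow of value at least $F-\zeta-\eps/4$, and we repeat the first step on those edges alone.
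\end{proof}

Because the running time is linear in $L$, exact solutions are also cheap.

\begin{thm}\label{thm:exact}
Suppose that \eqref{eq:lp} is feasible, $\mA$ is two-sparse, all data are integers of absolute value at most $U$, and all square subdeterminants of $\mA$ have absolute value at most a given integer $\chi\ge1$. With high probability we can compute an optimal solution in time $\ot(m\log(U\chi))$. This is $\ot(m\log U)$ for ordinary minimum cost flow, where $\chi=1$, and it is always $\ot(mn\log U)$, since we may take $\chi=(2U)^n$.
\end{thm}
\begin{proof}
The coordinates of a vertex of the feasible polytope have a common denominator of at most $\chi$. So each coordinate takes at most $Y=3U\chi^2$ values over all vertices, and distinct vertex costs differ by at least $\chi^{-2}$. Let $J=16m^2YU\chi^2$. Add to each $c_i$ an independent uniform element of $\{1/J,\dots,4mY/J\}$. This changes the cost of any point by at most $\chi^{-2}/4$, so an optimal vertex for the new costs is optimal for the old ones.

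With the other costs fixed, the optimum is a concave function of $c_i$ with at most $Y$ linear pieces. Optimal vertices can differ in coordinate $i$ only at a breakpoint. So with probability at least $3/4$ there is a unique optimum $x^\circ$. Every other vertex then costs at least $1/(J\chi^2)$ more.

Let $x$ be the output of Theorem~\ref{thm:main} for the new costs. By the sensitivity theorem for linear systems \cite[Theorem 10.5]{Schrijver}, $x$ is within $m\chi\eps$ of a feasible point in the $\ell_\infty$ norm. Writing that point as a convex combination of vertices gives $\norm{x-x^\circ}_\infty\le(mU\chi)^{O(1)}\eps$. Choose $\eps=(mU\chi)^{-O(1)}$ so that this is less than $1/(2\chi)$. Each coordinate of $x^\circ$ is either at a bound or at least $1/\chi$ away from both bounds, so $x$ tells us which are at a bound.

The other coordinates correspond to linearly independent rows of $\mA$. Viewed as edges, these rows form a graph with at most one cycle per component, so elimination recovers $x^\circ$ in linear time. We repeat $O(\log(mL))$ times and return the cheapest feasible result.
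\end{proof}

\appendix
\section{Technical Lemmas}

\subsection{Graphs with Arbitrary Capacities}\label{app:scales}

We treat each scale of capacities separately, which is a standard device. The point to check is that each vertex lies in few sets.

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Let $m$ bound the number of edges. Suppose first that the capacities are integers of size $m^{O(1)}$. Take the union of $O(\log(mL))$ independent outputs of Theorem~\ref{thm:rst}. Replace the $\ot(1)$ sets that contain $0$ by their complements, and drop empty sets. For $d\in\R^n$, the maximum of $d^Tp$ over $\TV(p)\le1$ is the minimum congestion of routing $d$ to vertex $0$. With high probability this is at most $\ot(1)\max_S|d(S)|/\capa(S)$ for all $d$. So the unit ball of $\TV$ lies in $\ot(1)$ times the convex hull of the vectors $\pm\one_S/\capa(S)$, which is the claim.

\emph{Construction.} For general capacities, sort them and greedily choose thresholds, any two differing by a factor of at least two, so that each capacity lies in $[\tau,2\tau)$ for some threshold $\tau$. Fix $\tau$. The \emph{fine} parts are the components formed by the edges of capacity at least $2\tau$. The \emph{coarse} parts are the components formed by the edges of capacity at least $\tau/(8m)$. The \emph{root} of a coarse part $X$ is the fine part containing $0$ if $0\in X$, and a largest fine part of $X$ otherwise. Let $X^\circ$ be $X$ without its root.

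If $X^\circ$ is nonempty, form a graph by contracting each fine part in $X^\circ$ and contracting everything outside $X^\circ$ to vertex $0$. Its edges have capacity less than $2\tau$, and its cuts have capacity at least $\tau/(8m)$. Round the capacities up to multiples of $\tau/(8m^2)$. This at most doubles each cut and gives integer capacities of size $O(m^2)$. Apply the first case to this graph. Our family is the union of the resulting families, with the contractions undone.

\emph{Size.} If $v\in X^\circ$ for the threshold $\tau$, then as the cutoff falls from $2\tau$ to $\tau/(8m)$ the component of $v$ either doubles in size or acquires $0$. These ranges of cutoffs split into $O(\log m)$ classes of disjoint ranges. So $v\in X^\circ$ for only $O(\log^2m)$ thresholds, and $v$ lies in $\ot(1)$ sets. We maintain both partitions by union-find as $\tau$ decreases. The nonempty sets $X^\circ$ are found from the edges with capacity in $[\tau/(8m),2\tau)$, and each edge is of this kind for $O(\log m)$ thresholds. The graphs are built by scanning the edges at $X^\circ$. The total time is $\ot(m)$.

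\emph{Quality.} Any $p$ is an integral of signed indicators of its level sets, and $\TV(p)$ is the integral of their capacities. So it suffices to decompose $\one_S$ for a nonempty $S\subseteq[n]$. Let the largest capacity of an edge leaving $S$ lie in $[\tau,2\tau)$. Then $S$ is a union of fine parts. The edges between distinct coarse parts have total capacity at most $\tau/8\le\capa(S)/8$.

Let $S'\subseteq[n]$ be the union of the coarse parts whose root lies in $S$. Let $S_X$ be $X\setminus S$ for these parts and $X\cap S$ for the others. Then $S_X$ is a union of fine parts in $X^\circ$, and
\[
\one_S=\one_{S'}+\sum_X\pm\one_{S_X},\qquad\capa(S')\le\tfrac18\capa(S),\qquad\sum_X\capa(S_X)\le\tfrac54\capa(S).
\]
Each $\one_{S_X}$ decomposes in the family built for $\tau$ and $X$ at cost $\ot(1)\cdot\capa(S_X)$. We recurse on $S'$ until it is empty. The costs form a geometric series with sum $\ot(1)\cdot\capa(S)$.
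\end{proof}

\subsection{Solving the Equation in One Block}\label{app:prox}

\begin{proof}[Proof of Lemma~\ref{lem:prox}]
Let $f(u)=\phi_i(x_i+\mW_i^Tu)$, so that $\nabla^2f(0)=\mI$. For $s>0$ the function $F_{s,v}(u)=f(u)+\frac s2\norm{u-v}_2^2$ is self-concordant. Let $v_0=\nabla f(0)$ and $v_1=v_0+\sigma w$. We need $u$ with $\norm{\nabla F_{1,v_1}(u)}_2\le\sigma\zeta$, and then we return $\tilde a_i=u/\sigma$.

Let $\lambda$ be the norm of $\nabla F_{s,v}(u)$ with respect to $(\nabla^2f(u)+s\mI)^{-1}$. A Newton step reduces $\lambda<1$ to at most $(\lambda/(1-\lambda))^2$ \cite[Theorem 4.1.14]{Nesterov}. Suppose that $\lambda\le1/10$. Then $s(u-v)$ has norm at most $\sqrt\nu+1/10$ with respect to the same matrix. So multiplying $s$ by a factor within $1\pm1/(20\sqrt\nu)$ leaves $\lambda\le1/5$. Replacing $v_0$ by $v_1$ adds at most $\sqrt s\,\sigma\norm w_2$ to $\lambda$, so it leaves $\lambda\le1/5$ if $s\le1/(100\sigma^2\norm w_2^2)$. In either case one Newton step restores $\lambda\le1/10$.

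We start at $u=0$, $s=1$, $v=v_0$, where $\lambda=0$. We lower $s$ until $v_0$ can be replaced by $v_1$, and then raise $s$ back to $1$. This takes $O(\log(2+\sigma\norm w_2))=O(\log(mL))$ Newton steps. Each of them changes $\nabla^2f$ by at most a constant factor, so $\norm{\nabla^2f(u)}_2\le(mL)^{O(1)}$. Further Newton steps converge quadratically and together change $\nabla^2f$ by at most a constant factor. Since $\sigma\ge e^{-O(L)}$, after $O(\log(mL))$ of them the gradient has Euclidean norm at most $\sigma\zeta$.
\end{proof}

\end{document}
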